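\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsmath,geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\K}{\mathsf K}

\begin{document}
\title{Nikodym maximal inequalities beyond constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B25}
\keywords{Nikodym maximal function, Kakeya maximal function, Jacobi fields, polynomial partitioning.}

\begin{abstract}
We prove the $L^p$ Nikodym maximal inequality for an open and dense set of metrics on any closed $d$-manifold, in a range $p\le p_d$ with $p_d/d\to0.5157\ldots$. For $d\ge52$ this passes the exponent $(d+2)/2$, which Xi obtained in constant curvature and which cannot be exceeded for arbitrary metrics. The key ingredient is a bound on the degeneration of Jacobi fields. Combined with an entropy form of the Katz--Tao iteration, the same scheme gives an exponent asymptotic to $(0.5996\ldots)d$ in constant curvature.
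\end{abstract}
\maketitle

\section{Introduction}
In this paper, we show that in high dimensions the Nikodym maximal function of a generic metric is better behaved than that of the worst metric, by an amount proportional to the dimension. In particular, Wolff's exponent $(d+2)/2$ can be reached and passed without constant curvature.

Let $(M,g)$ be a closed Riemannian manifold of dimension $d\ge3$, and fix a length smaller than half its injectivity radius. Let $f_\delta^{**}(x)$ be the supremum of the averages of $|f|$ over $\delta$-neighborhoods of geodesics of that length through $x$. We consider the inequality
\begin{equation}\label{nik}
\|f_\delta^{**}\|_{L^q(M)}\le C_\epsilon\delta^{1-\frac dp-\epsilon}\|f\|_{L^p(M)}\qquad(\epsilon>0).
\end{equation}
For the Kakeya maximal function $f^*_\delta(\xi)$, where the supremum is over unit $\delta$-tubes in $\R^d$ parallel to $\xi$, its counterpart is
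\begin{equation}\label{kak}
\|f_\delta^{*}\|_{L^q(S^{d-1})}\le C_\epsilon\delta^{1-\frac dp-\epsilon}\|f\|_{L^p(\R^d)}.
\end{equation}
The Euclidean conjecture is that both hold for $p\le d$ and $q=(d-1)p'$.

Wolff \cite{Wo} proved this for $p\le(d+2)/2$. Sogge \cite{So} extended the Nikodym bound to constant curvature for $d=3$, and Xi \cite{Xi} did so for every $d$. Gao, Liu and Xi \cite{GLX} later reduced the constant curvature problem to the Euclidean one. Katz and Tao \cite{KT} reached $p=(4d+3)/7$. Hickman, Rogers and Zhang \cite{HRZ} and Zahl \cite{Za} proved \eqref{kak} with $q=p$ for
\begin{equation}\label{hrz}
p\le\max_{2\le k\le d}\min\Big(d-k+2,\frac{d^2+k^2+d-k}{2d}\Big)=(2-\sqrt2)d+O(1).
\end{equation}
Following the solution of the set conjecture in $\R^3$ by Wang and Zahl \cite{WZ}, a proof of the maximal conjecture for $d=3$ was released in \cite{OAI}. According to \cite[\S1]{HLS}, a later preprint of OpenAI on local smoothing yields it in all dimensions. We have not examined that preprint, and nothing below depends on it.

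Variable curvature is different. Minicozzi and Sogge \cite{MS} proved \eqref{nik} for $p\le(d+1)/2$ and every metric, and found metrics for which it fails when $p>\lfloor(d+2)/2\rfloor$. In even dimensions the method of Bourgain and Guth \cite{BG} reaches this limit. Sogge \cite{So} obtained $p=7/3$ for $3$-manifolds of chaotic curvature. Dai, Gong, Guo and Zhang \cite{DGGZ} introduced a contact order condition, which Guo, Liu and Xi \cite{GuLX} used to gain a small amount over $(d+1)/2$ for generic phases in odd dimensions. Recent work such as \cite{G+,Na,BC} treats families of curves with special structure. To our knowledge, no exponent above $(d+2)/2$ was known for an open dense set of metrics. Our main result is the following.

\begin{theorem}\label{T1}
Put
\[
m=\Big\lceil\frac d2\Big\rceil,\qquad s_*=\frac1d\sum_{i=0}^{m-1}\frac{i}{d-1-i},\qquad
p_d=1+\frac{(d-1)(1-s_*)+\frac{m(m-1)}{2d}}{2-s_*}.
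\]
On every closed $d$-manifold there is a $C^\infty$-open and dense set of metrics for which \eqref{nik} holds whenever $1\le p=q\le p_d$. One has
\[
p_d\ge\frac{d+1}2+\frac{d-3}{96},\qquad
\lim_{d\to\infty}\frac{p_d}d=\frac{13-8\log2}{20-8\log2}=0.5157\ldots
\]
\end{theorem}

The metrics in question are those satisfying the explicit condition \eqref{J} below. In constant curvature our scheme gives more. Let $\alpha=1.67513\ldots$ be the root of $\alpha^3-4\alpha+2$ in $(1,2)$.

\begin{theorem}\label{T2}
Let $d\ge5$ and let $M$ have constant curvature. Then \eqref{nik} and \eqref{kak} hold for $1\le p\le1+(d-1)/\alpha$ with $q=(d-1)p'$, and also for
\[
1\le p=q\le\tilde p_d:=1+\max_{c\in\{0,\dots,d-1\}}\frac{d-1+(\alpha-1)c}{(\frac d{d-1})^c+\alpha-1}.
\]
\end{theorem}

Here $\tilde p_6=4.026\ldots$ and $\tilde p_d/d\to0.5996\ldots$. Thus $\tilde p_d$ exceeds \eqref{hrz} for $d=6$ and for all large $d$. It also exceeds the Minkowski dimension bound $1+(d-1)/\alpha$ of \cite{KT}.

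{\bf Remark:} If the announced Euclidean result is correct, it supersedes Theorem \ref{T2}. It does not contain Theorem \ref{T1}, since geodesics can be straightened only in constant curvature. We have not determined the optimal exponent for generic metrics, and in Theorem \ref{T1} we do not obtain $q=(d-1)p'$.

Our partitioning is a variant of those in \cite{HRZ,Za}, and we count curves by the method of Katz and Rogers \cite{KR}, as do \cite{DGGZ,GuLX}. The contact order in those papers concerns a Jacobian determinant, which can vanish to order about $d^2$. What is new here is the simultaneous control of minors of all sizes: only a few directions can degenerate to high order. Section 2 proves Theorem \ref{T1}. Section 3 proves Theorem \ref{T2} by replacing one inequality in that proof.

\section{Nikodym maximal function for generic metrics}
Throughout, $n=d-1$ and $\delta=1/N$, where $N$ is a power of two. We write $[x]_\rho$ for the lower corner of the dyadic cube of side $\rho$ containing $x$. A \emph{window} is a dyadic interval. Constants in $O(\epsilon)$ depend only on $d$. Other constants may depend on $\epsilon$ and the metric, but not on $N$, which we take large.

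\subsection{Preliminaries}
Cut the unit tangent bundle and the geodesics into finitely many small pieces, and foliate each set of base points by hypersurfaces transverse to the geodesics. It suffices to prove \eqref{nik} for one piece, with the left side taken over one hypersurface. All bounds below are uniform in the hypersurface by compactness.

We label the geodesics by $w=(y,z)\in[0,1]^{2n}$, where $y$ is the base point and $z$ the direction. In suitable coordinates the arcs under consideration are graphs $(t,\Gamma(t;w))$, $0\le t\le1$, with $\Gamma$ smooth. If the pieces are small, then
\begin{equation}\label{bilip}
w\mapsto\Big(\Gamma(t;w),\frac{\Gamma(t';w)-\Gamma(t;w)}{t'-t}\Big)\quad\text{is bi-Lipschitz, uniformly in }t\ne t'.
\end{equation}
Along with $\Gamma$ we consider its \emph{rescalings}
\[\theta^{-1}\big(\Gamma(t;w_0+\theta w)-\Gamma(t;w_0)\big)\]
to dyadic cubes $w_0+\theta[0,1]^{2n}$. They satisfy \eqref{bilip} and have uniformly bounded derivatives. Their $w$-derivatives are values of $\partial_w\Gamma$.

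A \emph{configuration} is a finite set $\LL$ of labels whose $y$-coordinates are $\delta$-separated, together with sets $Y(w)\subset\delta\mathbb Z\cap[0,1)$, $w\in\LL$, of a common cardinality $S$. An \emph{incidence} is a pair $(w,t)$ with $t\in Y(w)$, and its \emph{point} is $P=(t,[\Gamma(t;w)]_\delta)$. Let $E$ be the set of these points. We say that $\K(p)$ holds if
\begin{equation}\label{Kp}
\#E\ge c_\epsilon N^{-n-\epsilon}S^p\,\#\LL
\end{equation}
for every $\epsilon>0$, every $N$ and every configuration, uniformly over all rescalings. Clearly $\K(1)$ holds.

A tube average of $|f|$ is at most $C\delta\sum_tF(t,[\Gamma(t;w)]_\delta)$, where $F$ is the mean of $|f|$ over balls of radius $C\delta$. With $S=\lceil\lambda N\rceil$, \eqref{Kp} is the restricted weak type $(p,p)$ bound at level $\lambda$ for this discrete operator. Interpolating with the trivial bounds, we see that $\K(p)$ implies \eqref{nik} with $q=p$.

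Fix a small $\epsilon$ and a power of two $K$ that is large in terms of $\epsilon$. The \emph{scales} are $\delta$ and the numbers $K^{-l}\ge\delta$, $l\ge0$. In proving \eqref{Kp} we may lose $N^{O(\epsilon)}$, so we may assume the configuration is \emph{regular}:
\begin{itemize}
\item[(a)] $\LL$ lies in a cube $B_0$ of side $N^{-\epsilon}$, and all $Y(w)$ lie in one window $I_0$ whose length is a scale at most $N^{-\epsilon}$;
\item[(b)] for each scale $r$, every $Y(w)$ meets the same number $W(r)$ of windows of length $r$, each in $S/W(r)$ points;
\item[(c)] $S\ge N^\epsilon$.
\end{itemize}
Property (a) follows by pigeonholing. For (b), make the branching numbers of each $Y(w)$ constant powers of two, one level at a time from the bottom, and pigeonhole their sequence. This costs $(C\log K)^{C\log N/\log K}\le N^\epsilon$. If (c) fails, then $\#E\ge S$ suffices. On $I_0\times B_0$, $\Gamma$ is within $\delta$ of a Taylor polynomial $\tilde\Gamma$ of degree $O(1/\epsilon)$.

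For $J\subset\{1,\dots,d\}$ let $\pi_J$ be the coordinate projection of $\R^d$ to $\R^J$. An \emph{$(r,c)$-grain} is a semialgebraic set $A$ of bounded complexity and diameter $O(r)$ with the following property. Whenever $|J|>d-c$, the set $\pi_JA$ lies within $O(\delta)$ of the zero set of a nonzero polynomial of bounded degree. For $r\ge\delta$, an $O(\delta)$-neighborhood of a grain is again a grain. An $(r,c)$-grain is also an $(r,c')$-grain for $c'\le c$.

\begin{lemma}\label{vol}
An $(r,c)$-grain satisfies $|\pi_JA|\lesssim r^{\min(|J|,d-c)}\delta^{(|J|-d+c)_+}$.
\end{lemma}
\begin{proof}
This is clear for $|J|\le d-c$. Otherwise let $B=\pi_JA$. By Wongkew's theorem \cite{Won}, the $\delta$-neighborhood of a hypersurface of bounded degree fills $O(\delta/\rho)$ of any cube of side $\rho\ge\delta$. So for some $\rho=O(\delta)$, $B$ fills at most half of every such cube. By averaging, there is $v\in[0,\rho]^J$ with $|B\setminus(B-v)|\ge|B|/2$. Every line meets $B$ in boundedly many intervals. Translating one coordinate at a time therefore gives $|B|\lesssim\delta\sum_{i\in J}|\pi_{J\setminus\{i\}}A|$, and we conclude by induction.
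\end{proof}

\subsection{Multiplicity argument}
We first control curves that stay close together.

\begin{lemma}\label{thin}
Assume $\K(p)$ with $p\le d$, and let $r$ be a scale. From a regular configuration one can remove $O(N^{-2\epsilon}S\#\LL)$ incidences so that at most $N^{O(\epsilon)}r^{-n}W(r)^{1-p}$ of the others share any given value of $(P,[w]_{\delta/r})$.
\end{lemma}
\begin{proof}
Let $W=W(r)$. The labels $\LL_Q$ in a dyadic cube $Q$ of side $\delta/r$ form a configuration of thickness $r$ for the rescaling to $Q$. As times we use the left endpoints of the $W$ windows met by $Y(w)$. The original point $P$ and the cube $Q$ determine the rescaled point up to $O(1)$ choices.

Call a rescaled point rich if it has more than $\mu_0=N^{3d\epsilon}r^{-n}W^{1-p}$ incidences. Suppose the rich points carry a fraction $\zeta>0$ of the rescaled incidences. There are then at most $\zeta W\#\LL_Q/\mu_0$ of them. On the other hand, a fraction $\zeta/2$ of the curves have at least $\zeta W/2$ rich points each. By $\K(p)$ there are $\gtrsim N^{-\epsilon}r^n\zeta^{p+1}W^p\#\LL_Q$ rich points. Hence $\zeta\lesssim N^{-2\epsilon}$, and we remove the corresponding incidences.
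\end{proof}

Next is a localized form of the bush argument. We use Shannon entropy $H$ and mutual information $I$. Let $(L,T)$ be a random incidence, with any distribution, and let $P$ be its point. Let $Z$ be a function of $P$ that determines the window of length $r$ containing $T$. Put
\[\mu=H(L|P),\qquad\mu_r=H(L\,|\,P,[L]_{\delta/r}).\]
Since $Z$ is a function of $P$,
\begin{equation}\label{chain}
H(P|Z)=H(L|Z)+H(T|L,Z)-\mu.
\end{equation}

\begin{lemma}\label{bush}
With $\kappa=1$,
\begin{equation}\label{local}
(1+\kappa)\mu\le n\log N+\kappa\big(H(L|Z)+\mu_r+n\log r\big)-nH(T|L,Z)+O(\epsilon\log N).
\end{equation}
\end{lemma}
\begin{proof}
Let $T'$ be an independent copy of $T$ given $(L,Z)$, let $P'$ be its point, and let $Q=[L]_{\delta/r}$. By \eqref{bilip}, the pair $(P,P')$ leaves $O\big((rN/(1+N|T-T'|))^n\big)$ choices for $Q$. Splitting according to the dyadic size of $T-T'$ gives
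\[H(T|L,Z)\le H(T-T')\le\E\log(1+N|T-T'|)+O(\log\log N).\]
Therefore
\[H(Q|P,P')\le n\log(rN)-nH(T|L,Z)+O(\log\log N).\]
Also, by \eqref{chain},
\[I(Q;P'|P)\le I(L;P'|P)\le H(P|Z)-H(T|L,Z)=H(L|Z)-\mu.\]
The two left sides add up to $H(Q|P)=\mu-\mu_r$.
\end{proof}

\subsection{Jacobi fields}
Take a unit speed geodesic and $n$ linearly independent normal Jacobi fields along it. In a parallel orthonormal frame they are the columns of an $n\times n$ matrix $J(t)$ with $J''+RJ=0$, where $R(t)$ is symmetric. Over $\R[[t]]$ we have a Smith normal form
\[C^TJG=\operatorname{diag}(t^{a_1},\dots,t^{a_n}),\qquad\infty\ge a_1\ge\dots\ge a_n\ge0,\]
with $C$ and $G$ invertible. Put $b_l=\#\{i:a_i>l\}$ and $o_k=\sum_{i>k}a_i$. Then $o_k$ is the least order of vanishing at $t=0$ of an $(n-k)\times(n-k)$ minor of $J$. Our hypothesis is that, for every geodesic, every origin on it and every such $J$,
\begin{equation}\label{J}
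\sum_{l\ge0}b_l^2=\sum_{i=1}^n(2i-1)a_i=o_0+2\sum_{k\ge1}o_k\le d^2.
\end{equation}
The two equalities here are identities.

Write $J_0=J(0)$ and $J_1=J'(0)$, and let $c_i,g_j$ be the columns of $C,G$. For $j\le b_1$ we have $Jg_j=O(t^2)$, so
\begin{equation}\label{uj}
J_0g_j(0)=0,\qquad u_j:=J_1g_j(0)=-J_0g_j'(0).
\end{equation}
The $u_j$ are independent, because $J_0$ and $J_1$ have no common kernel. They lie in the range of $J_0$, which is orthogonal to $c_i(0)$ for $i\le b_0$. In particular, for every metric,
\begin{equation}\label{b01}
b_0+b_1\le n.
\end{equation}

\begin{lemma}\label{generic}
The metrics satisfying \eqref{J} form an open and dense set.
\end{lemma}
\begin{proof}
Each $o_k$ is upper semicontinuous, and the unit tangent bundle and the Grassmannian are compact. This gives openness.

For density, work in $\mathcal R=\R[t]/(t^{d^2+1})$. If \eqref{J} fails, then $\sum_{l\le d^2}b_l^2\ge d^2+1$. The group $GL_n(\mathcal R)^2$ has finitely many orbits on $n\times n$ matrices over $\mathcal R$. The tangent space to the orbit of $J$ consists of the $\dot J$ for which $c_i^T\dot Jg_j$ is divisible by $t^{\min(a_i,a_j)}$ for all $i,j$. So it is cut out by the $\sum_{l\le d^2}b_l^2$ independent functionals
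\[\Lambda^l_{ij}(\dot J)=\text{the coefficient of }t^l\text{ in }c_i^T\dot Jg_j,\qquad i,j\le b_l.\]

We claim that the map taking $(J_0,J_1)$ and the jet of $R$ to $J$ is transverse to the orbits. It suffices to find, for each $l$, variations that give $\Lambda^l$ arbitrary values and annihilate $\Lambda^{l'}$ for $l'<l$. For $l=0$ vary $J_0$, and for $l=1$ vary $J_1$. Now let $X$ be a symmetric matrix. For $l=2$, vary $J_1$ by $XJ_0$, so that $\dot J=tXJ_0+O(t^3)$. For $l\ge3$, vary $R$ by $t^{l-3}X$, so that
\[\dot J=-\frac{t^{l-1}XJ_0}{(l-1)(l-2)}-\frac{t^lXJ_1}{l(l-1)}+O(t^{l+1}).\]
In both cases $\dot Jg_j=O(t^l)$ for $j\le b_0$, so the lower functionals vanish. By \eqref{uj}, $\Lambda^l_{ij}(\dot J)$ is a fixed nonzero multiple of $c_i(0)^TXu_j$. The vectors $c_i(0),u_j$ with $i,j\le b_l$ are jointly independent, so these numbers can be prescribed freely. This proves the claim.

The data violating \eqref{J} thus form a semialgebraic set of codimension at least $d^2+1$. This set is invariant under change of basis of the $n$ fields. Hence its projection to the jets of $R$ has codimension at least $d^2+1-n^2=2n+2$. The unit tangent bundle has dimension only $2n+1$.

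In Fermi coordinates $(t,x)$ along a geodesic, adding $-\langle\dot R(t)x,x\rangle dt^2$ to the metric preserves the geodesic and its parallel frame, and adds $\dot R$ to $R$. By compactness there is a finite dimensional family of perturbations for which the jet of $R$, in local frames, is a submersive function of the parameter at every unit vector. The pairs (parameter, unit vector) at which \eqref{J} fails have codimension at least $2n+2$. So almost every small parameter gives a metric satisfying \eqref{J}.
\end{proof}

\begin{lemma}\label{count}
Assume \eqref{J} and take a regular configuration. Let $A$ be an $(r,c)$-grain with $1\le c\le n$ and $rN=N^u$, $0\le u<1$. Let $I\subset I_0$ be a window of length $r'\in[\delta,r]$. The number of $w\in\LL$ whose curve lies in $A$ throughout $I$ is at most
\begin{equation}\label{PW}
N^{n-\beta(c,u)+O(\epsilon)}(r/r')^{d^2+1},
\end{equation}
where $\beta(c,u)=\min(1,ud/c)\,\frac{c(c-1)}{2d}$.
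\end{lemma}
\begin{proof}
Let $A'$ be a closed $C\delta$-neighborhood of $A$. Consider the compact semialgebraic set of $w\in B_0$ with $(t,\tilde\Gamma(t;w))\in A'$ for all $t\in I$. It contains the $\delta$-ball in $B_0$ about each label being counted. So the number of labels is $O(N^n)$ times the measure of its projection to $y$.

Choose a semialgebraic section of this projection, of bounded complexity \cite{KR}. Its closure has dimension at most $n$. By the Yomdin--Gromov lemma \cite{Bu}, the closure is the union of boundedly many images of maps $\phi:[0,1]^n\to\R^{2n}$ whose derivatives up to order $\lceil d/\epsilon\rceil+2$ are bounded by one. Fix $\phi$ and an interior point $v_0$. Write $D\phi(v_0)=Q\Sigma O$, where $Q$ has orthonormal columns, $\Sigma$ is nonnegative and diagonal, and $O$ is orthogonal. By the area formula, it is enough to bound $N^n\det\Sigma$ by \eqref{PW}.

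Put $J(t)=\partial_w\Gamma(t;\phi(v_0))Q$. Up to a change of frame and of parameter, this is a matrix of $n$ independent normal Jacobi fields. At each $(t,w,Q)$, some minor of size $n-k$ has a nonzero derivative of order $o_k$, and it remains nonzero nearby. A finite cover now gives exponents $a_i$ satisfying \eqref{J} and \eqref{b01} for which
\begin{equation}\label{lower}
\sup_{t\in I}\|\wedge^{n-k}J(t)\|\gtrsim(r')^{o_k}\qquad(0\le k\le n).
\end{equation}

For an upper bound, take a cube of side $N^{-\epsilon}$ containing $v_0$. For $t\in I$ and $v$ in this cube, $\Gamma(t;\phi(v))$ is within $O(N^{-d})$ in $C^1$ of a polynomial $F(t,v)$ of bounded degree. Choose $n-k$ of the variables $v$ and $n-k$ components of $F$, and freeze the other variables at $v_0$. Keeping $t$ as a coordinate, we get a polynomial map whose Jacobian is the corresponding minor of $D_vF$. Its image lies in a projection of an $O(\delta)$-neighborhood of $A$. By B\'ezout's theorem, the integral of the absolute value of the minor is bounded by a constant times the measure of that projection. The supremum of a polynomial of bounded degree on a box is comparable to its mean modulus. Thus Lemma \ref{vol} gives, with $\tau=1-u$,
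\[\sup_{t\in I}\|\wedge^{n-k}(J(t)\Sigma)\|\lesssim N^{O(\epsilon)}\frac r{r'}N^{-\sum_{i>k}\theta_i},\qquad
\theta_i=\begin{cases}1,&i\le c,\\ \tau,&i>c.\end{cases}\]
The entries of $\Sigma$ are bounded, so the left side is $\gtrsim\det\Sigma\cdot\sup_I\|\wedge^{n-k}J\|$. With \eqref{lower} this yields
\[\det\Sigma\lesssim N^{O(\epsilon)-\Phi_k}(r/r')^{d^2+1},\qquad\Phi_k=\sum_{i>k}(\theta_i-\tau a_i).\]

It remains to find $k$ with $\Phi_k\ge\beta(c,u)$. If $u=0$, take $k=n$. Otherwise, for $i\le b_0$ write $\min(1,\tau a_i)=\tau+ux_i$. Then $0\le x_i\le1$, and $x_i=0$ for $i>b_1$. Set $x=\sum x_i$ and $\nu=n-b_0$, so that $x\le b_1\le\nu$. From \eqref{J},
\[\tau d^2\ge\tau b_0^2+u\sum(2i-1)x_i\ge\tau b_0^2+ux^2.\]
Since $b_0=d-(\nu+1)$, this gives $x^2\le\tau(d^2-b_0^2+x^2)\le2d\tau(\nu+1)$. Using $\nu\ge x$ again,
\[\tau\nu\ge\frac{x^2}{2d}\cdot\frac{x}{x+1}\ge\frac{x(x-1)}{2d}.\]
If $x\ge c$, take $k=b_1$. Then $\Phi_k=\tau\nu\ge\beta(c,u)$. If $x<c$, take $k=\#\{i:\tau a_i\ge1\}\le x$. Then
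\[\Phi_k=\tau\nu+u(c-x)\ge\min(1,ud/c)\Big(\frac{x(x-1)}{2d}+\frac cd(c-x)\Big)\ge\beta(c,u).\qedhere\]
\end{proof}

\subsection{A key lemma}
In this subsection we assume \eqref{PW} for some function $\beta$ that is nondecreasing in $u$ and satisfies $\beta(c,\sigma u)\ge\sigma\beta(c,u)$ for $0\le\sigma\le1$. Fix $m\le n$ and numbers $0=s_0\le\dots\le s_m=s<1$. Let $\eta$ be the concave function with $\eta(0)=0$ and slope $n-c$ on $[s_c,s_{c+1}]$. We require
\begin{equation}\label{adm}
\eta(s_c)\le\beta(c,1-s_c)\qquad(1\le c\le m).
\end{equation}

\begin{lemma}\label{key}
For a regular configuration there are a scale $r$, a set of at least $N^{-\epsilon}S\#\LL$ incidences, and a partition of their points into cells, with these properties. Each cell lies in a dyadic $r$-cube, and $W(r)\ge N^{-O(\epsilon)}S^s$. The retained incidences of each curve meet at most $N^{O(\epsilon)}S^s$ cells. Each cell carries at most $N^{n+O(\epsilon)}S^{1-s-\eta(s)}$ retained incidences.
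\end{lemma}
\begin{proof}
Choose an integer $D$ large in terms of $\epsilon$. We perform $i_*=\lfloor s\log S/\log D\rfloor$ steps. Constants $C$ independent of $D$ then satisfy $C^{i_*}\le N^{\epsilon^3}$. Let $k=\lceil\epsilon^2\log N/\log D\rceil$, and let $r_i$ be the smallest scale with $W(r_i)\le D^i$. For $i\le i_*+k$ we have $D^i\le S$, and hence
\begin{equation}\label{ri}
D^i/K\le W(r_i)\le D^i,\qquad r_iN\ge SD^{-i}.
\end{equation}

At stage $i$ each cell will lie in an $r_i$-cube. The retained times of each curve will be divided into at most $M_i$ consecutive blocks, each belonging to one cell. To \emph{cut at scale $r$} means to divide the cells by dyadic $r$-cubes, and keep only the most popular residue class of cubes modulo a large constant. A fixed fraction of the incidences survives, and within a window of length $r$ each curve meets at most one retained cube. We start by cutting at scale $r_0$, so $M_0=1$.

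\emph{One step.} For each cell and each nonempty $J\subset\{1,\dots,d\}$, apply the Guth--Katz theorem \cite{GK} to the $\pi_J$-images of its points, weighted by their incidences. This gives a nonzero polynomial $Q_J$ on $\R^J$ of degree at most $D$ such that each component of $\{Q_J\ne0\}$ carries at most a fraction $CD^{-|J|}$ of the weight.

Choose $C_0$ so that each point is within $C_0\delta$ of the corresponding point of the graph of $\tilde\Gamma$. Call $J$ \emph{free} for $P$ if $\pi_JP$ is farther than $C_0\delta$ from $\{Q_J=0\}$. The empty set is always free. Assign to each point a free set of largest size. Keep only the incidences with the most popular assigned set $J_i$, the same for all cells, and put $c_i=d-|J_i|$.

For each cell, let $A$ be the set of points over its time window that are within $C_0\delta$ of its cube, and whose $\pi_J$-images are within $2C_0\delta$ of $\{Q_J=0\}$ for all $|J|>d-c_i$. This is an $(r_i,c_i)$-grain. It contains $(t,\tilde\Gamma(t;w))$ for each retained incidence of the cell. Each polynomial curve meets $A$ over $O_D(1)$ intervals. Discard an incidence if its interval is shorter than $2r_{i+k}$. Finally, divide the cell by the components of $\{Q_{J_i}\ne0\}$, if $J_i\ne\emptyset$, and cut at scale $r_{i+1}$.

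A polynomial curve having a retained point crosses $\{Q_{J_i}=0\}$ at most $CD$ times. So $M_{i+1}\le CDM_i+D^{i+1}$, and $M_i\le(CD)^i$ after enlarging $C$. The short intervals account for at most
\[O_D(1)M_iS/W(r_{i+k})\le N^{-\epsilon^2/2}S\]
times on each curve. This is negligible beside the fraction $N^{-\epsilon^3}$ that survives the pigeonholing. With $r=r_{i_*}$, all assertions but the last now follow.

\emph{The size of the cells.} Write the largest number of incidences in a cell at stage $i$ as $N^nSD^{-i}e^{-y_i}$. Then $y_0\ge-C$, and the partition gives
\begin{equation}\label{rate}
y_{i+1}\ge y_i+(n-c_i)\log D-C,
\end{equation}
with $C$ independent of $D$. Put $x_i=i\log D/\log S$. Call step $i$ \emph{good} if $r_i/r_{i+k}\le N^\epsilon$. Since $\prod_i(r_i/r_{i+k})\le N^k$, at most $k/\epsilon$ steps are not good.

Every curve retained in a cell stays in an $O(\delta)$-neighborhood of $A$ over some window of length $r_{i+k}$. It has at most $KSD^{-i}$ incidences in the cell. At a good step, \eqref{PW} and \eqref{ri} therefore give
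\begin{equation}\label{jump}
y_{i+1}\ge\beta(c,1-x_i)\log S-O(\epsilon\log N)\qquad(1\le c\le\min(c_i,n)).
\end{equation}

Consider $\Delta_i=\eta(x_i)\log S-y_i$, and suppose $s_c\le x_i<s_{c+1}$. If $c_i\le c$, then \eqref{rate} and concavity give $\Delta_{i+1}\le\Delta_i+C$. Suppose $c_i>c$ and the step is good. By \eqref{adm},
\[\eta(x_i)\le\eta(s_{c+1})\le\beta(c+1,1-x_i),\]
so \eqref{jump} gives $\Delta_{i+1}\le O(\epsilon\log N)$. Any other step increases $\Delta_i$ by $O(\log D)$, and these increases total $O(\epsilon\log N)$. Thus $\Delta_{i_*}\le O(\epsilon\log N)$, which is the last assertion.
\end{proof}

\subsection{Completion of the proof}
\begin{lemma}\label{iterate}
Assume \eqref{PW} and \eqref{adm} as above, and \eqref{local} for some $\kappa\in(0,1]$. Then $\K(p)$ holds for
\[p=1+\frac{n(1-s)+\kappa\eta(s)}{1+\kappa-\kappa s}.\]
\end{lemma}
\begin{proof}
Suppose $\K(p_0)$ holds, with $p_0\le d$. Apply Lemma \ref{key}, and remove the incidences in Lemma \ref{thin}. Let $(L,T)$ be uniform on the remaining ones, and let $Z$ be the cell. Up to errors $O(\epsilon\log N)$,
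\begin{gather*}
H(T|L,Z)=H(T|L)-H(Z|L)\ge(1-s)\log S,\\
H(L|Z)=H(L,T|Z)-H(T|L,Z)\le n\log N-\eta(s)\log S,\\
\mu_r+n\log r\le-(p_0-1)s\log S.
\end{gather*}
Inserting these in \eqref{local} gives $\mu\le n\log N-(p_1-1)\log S+O(\epsilon\log N)$, where
\[(1+\kappa)(p_1-1)=n(1-s)+\kappa\eta(s)+\kappa s(p_0-1).\]
Since $\log\#E\ge H(P)=H(L,T)-\mu$, this proves $\K(p_1)$. The map $p_0\mapsto p_1$ is a contraction with fixed point $p$. Starting from $\K(1)$, and using $S\le N$ to pass to the limit, we obtain $\K(p)$.
\end{proof}

To prove Theorem \ref{T1}, assume \eqref{J}. Take $m=\lceil d/2\rceil$ and $s_c=\frac1d\sum_{i<c}\frac i{n-i}$, so that $\eta(s_c)=c(c-1)/(2d)$. Each summand is at most one, so $s_c+c/d\le(2m-1)/d\le1$. Thus \eqref{adm} holds for the $\beta$ of Lemma \ref{count}. Lemma \ref{iterate} with $\kappa=1$ gives $\K(p_d)$, and Lemma \ref{generic} supplies the metrics. Finally,
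\[
p_d-\frac{d+1}2=\frac1{(2-s_*)d}\sum_{0\le i\le n/2}\frac{i(n/2-i)}{n-i}\ge\frac1{2dn}\cdot\frac{n^3-4n}{48}\ge\frac{d-3}{96}.
\]
The limit of $p_d/d$ follows from $s_*\to\log2-\frac12$. \qed

\section{Kakeya and Nikodym maximal functions in constant curvature}
\subsection{Preliminaries}
From now on $n\ge4$ and $\Gamma(t;w)=z+ty$, a family that is invariant under rescaling. As in \S2.1, $\K(p)$ implies \eqref{kak} with $q=p$. Likewise, the bound
\begin{equation}\label{sharpq}
\#E\ge c_\epsilon N^{-\epsilon}S^p(N^{-n}\#\LL)^{p/q}
\end{equation}
implies \eqref{kak} for $(p,q)$, when $q\ge p$.

In turn, \eqref{kak} implies \eqref{nik} in constant curvature. The argument follows \cite{GLX,Ta}. By Beltrami's theorem we may use charts in which geodesics are straight. Consider base points $(0,x)$ and lines $(t,x+tv)$. For dyadic $\rho\lesssim1$, set $f_\rho(\tau,x)=f(\pm\rho/\tau,x/\tau)$ on $1\le\tau\le2$. The part $\rho/2\le\pm t\le\rho$ of a tube average of $|f|$ is at most $C\rho$ times an average of $|f_\rho|$ over a $C\delta$-tube of slope $x$. Since $\|f_\rho\|_p\lesssim\rho^{-1/p}\|f\|_p$, we can sum in $\rho$ for $p>1$ and then integrate over parallel base hyperplanes. The case $p=1$ is trivial.

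Katz and Rogers \cite{KR} proved the following. If $A$ is semialgebraic of bounded complexity, at most $C_\epsilon|A|\delta^{1-d-\epsilon}\lambda^{-d}$ direction-separated unit $\delta$-tubes have a fraction $\lambda\ge\delta$ of their volume in $A$. With Lemma \ref{vol}, this gives \eqref{PW} with $\beta(c,u)=cu$. Our remaining task is to prove \eqref{local} with $\kappa=\alpha-1$.

\subsection{An auxiliary entropy inequality}
The geometric configuration below is that of the advanced iteration in \cite[\S4]{KT}. See \cite{Ob} for X-ray estimates based on \cite{KT}, and \cite{GR,PZ} for entropy formulations. We choose all slices at random, which lets us keep the sharp dependence on the density of $E$ in the tubes.

We use differential entropy $h$. A \emph{flag} is a random vector $(L,T)$ with a density, where $L=(U,V)\in\R^{2n}$ and $T\in\R$. Its point is $P=(T,X)$, with $X=U+TV$. It has \emph{size at most} $\Lambda\ge2$ if $\E\log(2+|(L,T)|)\le\Lambda$ and $h(L,T)\ge-\Lambda$. Write $A\succeq B$ if $A\ge B-\epsilon\Lambda-C_\epsilon$ for every $\epsilon>0$, uniformly over such flags.

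We use two consequences of Gibbs' inequality. First, $h(Y)\lesssim\E\log(2+|Y|)$. Hence all marginal and conditional entropies of a flag are $O(\Lambda)$. Second, a real variable $\xi$ of size $O(\Lambda)$ satisfies
\begin{equation}\label{gibbs}
\E\big|\log|\xi|\big|=O(\Lambda),\qquad h(\xi)\preceq\E\log|\xi|.
\end{equation}
For these, compare with densities proportional to $\min(|\xi|^{-1/2},|\xi|^{-2})$ and to $|\xi|^{-1}(1+\log^2|\xi|)^{-1}$, respectively.

\begin{lemma}\label{ent}
With $\gamma=1-1/\alpha$, every flag satisfies
\begin{equation}\label{X}
h(P)\succeq(1-\gamma)h(L)-(1-2\gamma)h(U|V)+\big(1+(1-\gamma)n\big)h(T|L).
\end{equation}
\end{lemma}
\begin{proof}
Put $e=h(P)$, $l=h(L)$, $v=h(V)$ and $\tau=h(T|L)$. Also put $\Delta=l-v$ and $b=h(V|P)=l+\tau-e$. Let $T'$ be an independent copy of $T$ given $L$, with point $P'$. For any $\gamma$, the substitution $(V,T)\mapsto(\rho V,T/\rho)$ changes both sides of \eqref{X} by $-\log\rho$. By \eqref{gibbs}, we may therefore assume $\E\log|T-T'|=0$, at the cost of a constant factor in $\Lambda$. Then $\tau\le h(T-T')\preceq0$. Since $2e\ge h(P,P')=l+2\tau$, \eqref{X} holds for $\gamma=1/2$.

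We show that \eqref{X} for $\gamma\in[1/3,1/2]$ implies \eqref{X} for
\[\gamma'=\frac{1+\gamma}{3+2\gamma-2\gamma^2}.\]
The iterates of $1/2$ decrease to $1-1/\alpha$, and all entropies are $O(\Lambda)$, so this suffices.

Let $Z$ be an auxiliary random vector with $h(L,T|Z)\ge-O(\Lambda)$. The conditional flags have size $O(\Lambda)$ on average. Averaging \eqref{X} and using $h(U|V,Z)\le\Delta$ gives, with $k=\gamma+(1-\gamma)n$,
\begin{equation}\label{cond}
h(P,Z)\succeq\gamma h(Z)+(1-\gamma)h(L,T,Z)-(1-2\gamma)\Delta+k\,h(T|L,Z).
\end{equation}

Sample a line $L_1$ and points $P_0,P_1$ on it. Then sample a line $L_2$ through $P_0$ and points $P_2,P_3$ on $L_2$. Finally sample a line $L_3$ through $P_3$ and points $P_4,P_5$ on $L_3$. Each choice is made independently, from the conditional law of $P$ given $L$ or of $L$ given $P$. Write $P_i=(T_i,X_i)$ and $T_{ij}=T_i-T_j$, and let $V_i$ be the slope of $L_i$. Set
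\begin{align*}
\xi&=\frac{T_{10}T_{23}}{T_{20}},&\nu&=X_3+\xi V_1=\frac{T_{23}}{T_{20}}X_1+\frac{T_{30}}{T_{20}}X_2,\\
\xi'&=\frac{T_{54}}{T_{53}}\xi,&\nu'&=X_4+\xi'V_1=\frac{T_{54}}{T_{53}}\nu+\frac{T_{43}}{T_{53}}X_5.
\end{align*}
Note that $\xi$ is injective in $T_2$, with $\partial\xi/\partial T_2=T_{10}T_{30}/T_{20}^2$. Every Jacobian below is a monomial in differences of two times on one line. Its logarithm has mean zero, so these changes of variables preserve entropy. Put
\[e_2=h(P_1,P_2,T_0),\qquad\tau_*=h(\xi|L_1,L_2,T_0,T_3)\ge\tau.\]
By \eqref{gibbs}, $e_2\preceq2e$, $\tau_*\preceq0$ and $h(\xi')\preceq0$.

First take $Z=(\nu,\xi,T_0,T_3)$ and the flag $(L_1,T_1)$. We have
\begin{align*}
h(P_1,Z)&=h(P_1,P_2,T_0,T_3)\preceq e_2,\\
h(L_1,T_1,Z)&=h(L_1,V_2,T_0,T_1,T_2,T_3)=l+b+4\tau,\\
h(T_1|L_1,Z)&=h(T_1,\xi|L_1,L_2,T_0,T_3)-\tau_*=2\tau-\tau_*.
\end{align*}
Thus \eqref{cond} gives
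\begin{equation}\label{one}
e_2\succeq\gamma h(Z)+(1-\gamma)(l+b+4\tau)-(1-2\gamma)\Delta+k(2\tau-\tau_*).
\end{equation}

Next take $Z'=(\nu',\xi',T_0,T_3,T_4)$ and the flag $(L_3,T_5)$. Write $\mathcal G=(L_1,L_2,L_3,T_0,T_3,T_4)$. Then
\begin{align*}
h(P_5,Z')&=h(Z,P_5,T_4)\preceq h(Z)+e,\\
h(L_3,T_5,Z')&=h(V_1,V_2',V_3,\xi,T_0,T_3,T_4,T_5)\ge v+2b+4\tau+\tau_*,\\
h(T_5|L_3,Z')&\ge h(T_5,\xi'|\mathcal G)-h(\xi'|\mathcal G)\succeq\tau+\tau_*.
\end{align*}
In the second line $V_2'$ denotes the intercept of $L_3$. For the inequality there, we condition all variables but $V_1$ on $L_1$, and then replace $V_2'$ by $V_2$, with Jacobian $T_{30}^n$.

The chain $P_0,P_3,P_4$ has the law of $P_1,P_0,P_2$, so $h(P_4,T_3|P_0)=e_2-e$. Also $h(\xi'|\mathcal G,T_5)=\tau_*$, and $h(X_4|Z')\le e-h(T)\le e-\tau$. Consequently
\begin{align*}
h(Z')&=h(V_1,P_4,\xi',T_0,T_3)-h(X_4|Z')\\
&\ge v+h(P_4,\xi',T_0,T_3|L_1)-e+\tau\ \ge\ v+2\tau+\tau_*+e_2-2e.
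\end{align*}
Now \eqref{cond} gives
\begin{equation}\label{two}
\begin{split}
h(Z)+e\succeq{}&\gamma(v+2\tau+\tau_*+e_2-2e)+(1-\gamma)(v+2b+4\tau+\tau_*)\\
&-(1-2\gamma)\Delta+k(\tau+\tau_*).
\end{split}
\end{equation}

Add $\gamma$ times \eqref{two} to \eqref{one}. The terms $h(Z)$ cancel. The coefficient of $\tau_*$ is $\gamma-(1-\gamma)k<0$, so that term can be dropped. Substituting $e_2\preceq2e$, $v=l-\Delta$ and $b=l+\tau-e$, we get
\[(3+2\gamma-2\gamma^2)e\succeq(2+\gamma-2\gamma^2)l-(1-2\gamma^2)\Delta+C_\gamma\tau,\]
where $C_\gamma=5+3\gamma-3\gamma^2+(2-\gamma-\gamma^2)n$. After division, the coefficients of $l$ and $\Delta$ are those of \eqref{X} for $\gamma'$. For $n\ge4$,
\[(3+2\gamma-2\gamma^2)\big(1+(1-\gamma')n\big)-C_\gamma=(2-\gamma)(\gamma n-1-\gamma)\ge0.\]
As $\tau\preceq0$, we may raise the coefficient of $\tau$ to the required one.
\end{proof}

\subsection{Completion of the proof}
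Put $\kappa=\alpha-1$. Rearranged, \eqref{X} reads
\begin{equation}\label{Xk}
(1+\kappa)h(P)\succeq(1-\kappa)h(V)+\kappa h(V,P)+d\,h(T|L).
\end{equation}
Return to the discrete variables of \S2.2. Let $y$ be the slope of $L$, let $\theta=\delta/r$, and let $t_Z$ be the left endpoint of the window determined by $Z$. Form a line $\tilde L$ whose slope $\tilde V$ is uniform in the $\theta$-cube containing $y$, and whose position at $t_Z$ is uniform in the $\delta$-cube containing that of $L$. Let $\tilde T$ be uniform in $[T,T+\delta)$. These three choices are independent.

Given $Z$, this flag has size $O(\log N)$ on average, and its point $\tilde P$ is within $O(\delta)$ of $P$. Up to errors $O(1)$,
\begin{align*}
h(\tilde P|Z)&\le H(P|Z)+d\log\delta,\\
h(\tilde V|Z)&=H([y]_\theta|Z)+n\log\theta\ge H(L|Z)+n\log r+n\log\theta,\\
h(\tilde V,\tilde P|Z)&\ge H(P|Z)+H([y]_\theta|P)+n\log\theta+d\log\delta,\\
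h(\tilde T|\tilde L,Z)&\ge H(T|L,Z)+\log\delta.
\end{align*}
Moreover $H([y]_\theta|P)\ge\mu-\mu_r-O(1)$, since $P$ and $[y]_\theta$ determine $[L]_\theta$ up to $O(1)$ choices. Apply \eqref{Xk} conditionally on $Z$ and use \eqref{chain}. The result is \eqref{local} with $\kappa=\alpha-1$.

First take $r=1$, $Z$ constant and $(L,T)$ uniform on all incidences. Then $\mu_r=O(1)$, and \eqref{local} becomes
\[\alpha\mu\le n\log(N/S)+(\alpha-1)\log\#\LL+O(\epsilon\log N).\]
Since $\log\#E\ge\log(S\#\LL)-\mu$, this is \eqref{sharpq} with $p=1+n/\alpha$ and $p/q=1/\alpha$, that is, $q=np'$. Interpolation with the $L^1\to L^\infty$ bound gives the first part of Theorem \ref{T2}.

For the second part, fix $m\le n$ and take $s_c=1-(n/d)^c$. By induction, $\eta(s_c)=c(1-s_c)$, which is \eqref{adm} for $\beta(c,u)=cu$. Lemma \ref{iterate} gives $\K(p)$ with
\[p=1+\frac{n+(\alpha-1)m}{(d/n)^m+\alpha-1}.\]
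Maximizing over $m$ finishes the proof. \qed

\end{document}
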